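\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\ZFC}{\operatorname{\mathsf{ZFC}}}
\newcommand{\CH}{\operatorname{\mathsf{CH}}}
\newcommand{\V}{{\mathbf V}}
\newcommand{\dom}{\operatorname{dom}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[There may be no extremally disconnected groups]{There may be no nondiscrete extremally disconnected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Extremally disconnected group, $F$-space, $p$-point, consistency}
\subjclass[2020]{03E35, 22A05, 54G05}
\begin{abstract}
A space is extremally disconnected if disjoint open sets have disjoint
closures. We prove that a nondiscrete extremally disconnected topological
group gives rise to a $p$-point or to a measurable cardinal. So it is
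consistent that there are no such groups, of any cardinality. This answers a
question asked by Arhangel'skii in 1967.
\end{abstract}
\maketitle

\section{Introduction}

All topological groups are Hausdorff, and need not be abelian. The identity is
denoted by $e$, and a \emph{neighborhood} always means a neighborhood of $e$.
A \emph{cozero set} is a set of the form $\{x: g(x)\neq 0\}$, where $g$ is a
continuous real function. A nonprincipal ultrafilter $U$ on $\omega$ is a
\emph{$p$-point} if for all $A_0,A_1,\ldots\in U$ there is $A\in U$ such that
every $A\setminus A_n$ is finite.

\begin{definition}
A completely regular space is
\begin{enumerate}
\item extremally disconnected if disjoint open sets have disjoint closures,
\item an $F'$-space if disjoint cozero sets have disjoint closures,
\item a $P$-space if countable intersections of open sets are open.
\end{enumerate}
An $F'$-group is a topological group which is an $F'$-space.
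\end{definition}

The following facts are standard (see \cite{GJ}).
\begin{enumerate}
\item Extremally disconnected spaces, basically disconnected spaces,
$F$-spaces and $P$-spaces are all $F'$-spaces.
\item A countable $P$-space is discrete.
\item Dense subspaces of $\beta\omega$ are extremally disconnected.
\end{enumerate}

A Ramsey ultrafilter $U$ gives two ways of putting an extremally disconnected
topology on a group. First, $U$ is a Hausdorff ultrafilter, so the ultrapower
of a countably infinite group by $U$, with its standard topology, is a dense
subspace of $\beta\omega$. Here the multiplication is not continuous. The
existence problem for Hausdorff ultrafilters was taken up by Bartoszy\'nski
and Shelah \cite{BS}, and a model without them is given by
Cancino-Manr\'{\i}quez \cite{Can}. Second, one can take $[\omega]^{<\omega}$
with symmetric difference and declare the subgroups $[A]^{<\omega}$, $A\in U$,
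to be basic neighborhoods. This is a nondiscrete extremally disconnected
\emph{topological} group (Sirota \cite{Sir} under $\CH$, Louveau \cite{Lou}).
Examples of a different kind were obtained from Martin's Axiom by Malykhin
\cite{Mal}.

Arhangel'skii \cite{Arh} asked in 1967 whether nondiscrete extremally
disconnected groups exist. After the examples above, the problem was whether
one can be found in $\ZFC$. Negative answers have been obtained for special
classes of groups. Protasov \cite{Pro} derived a $p$-point from a group whose
topology is maximal among those without isolated points. Zelenyuk \cite{Zel}
derived one from an extremally disconnected group that has a countable
discrete subset which is not closed. The strongest result is due to
Reznichenko and Sipacheva \cite{RS}: if there are no rapid ultrafilters, then
every \emph{countable} extremally disconnected group is discrete. Their theorem
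says nothing about groups in which all countable sets are closed. The parallel
problem of finding an $F'$-group which is not a $P$-space is studied in
\cite{Sip2}.

We prove that neither problem has a positive solution in $\ZFC$. No restriction
is placed on the size of the group, and we do not assume that it has a base of
open subgroups.

\section{The model}

Here we deduce the consistency result from theorems \ref{one}, \ref{two} and
\ref{three}. The first of them is the new ingredient. It is a theorem of
$\ZFC$ and is proved in sections \ref{val} and \ref{ppoint}.

\begin{theorem}\label{one}
If there is an $F'$-group which is not a $P$-space, then there is a $p$-point.
\end{theorem}

The other two are known. Part (1) of the next theorem is a case of a result of
Isbell (see \cite[12H]{GJ}). Part (2) is the analogue of Sirota's example for
a normal measure (see \cite{Sip1}). Proofs are included in section \ref{meas}.

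\begin{theorem}\label{two}
\begin{enumerate}
\item If a nondiscrete extremally disconnected group $G$ is a $P$-space, then
there is a measurable cardinal $\kappa\leq|G|$.
\item If $\kappa$ is measurable, then there is a nondiscrete extremally
disconnected group of size $\kappa$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Shelah, see \cite{Wim}]\label{three}
If $\ZFC$ is consistent, then so is $\ZFC$ together with the statement that
there are no $p$-points.
\end{theorem}

Simpler proofs of theorem \ref{three} can be found in \cite{CG} and
\cite{CGV}. In \cite{CG} the continuum can also be made arbitrarily large.

\begin{corollary}\label{cor}
Assume that there are no $p$-points. Then
\begin{enumerate}
\item every $F'$-group is a $P$-space,
\item there is a nondiscrete extremally disconnected group if and only if
there is a measurable cardinal.
\end{enumerate}
\end{corollary}
\begin{proof}
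Part (1) restates theorem \ref{one}. Extremally disconnected groups are
$F'$-groups, so (2) follows from (1) and theorem \ref{two}.
\end{proof}

\begin{theorem}\label{main}
If $\ZFC$ is consistent, then it is consistent with $\ZFC$ that every
extremally disconnected topological group is discrete and every $F'$-group is
a $P$-space.
\end{theorem}
\begin{proof}
Let $\V$ be a model without $p$-points. If $\V$ has a strongly inaccessible
cardinal, pass to $\V_\kappa$, where $\kappa$ is the least one. This changes
neither the subsets of $\omega$ nor the ultrafilters on $\omega$. In either
case we have a model of $\ZFC$ without $p$-points and without measurable
cardinals, and corollary \ref{cor} applies.
\end{proof}

Sirota's group is countable and nondiscrete, so both statements of theorem
\ref{main} fail under $\CH$. Hence both are independent of $\ZFC$.

\section{Valuations}\label{val}

In this section and the next, $G$ is a fixed $F'$-group.

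Since $G$ is completely regular, every neighborhood contains a symmetric
cozero neighborhood. Finite intersections of cozero sets are cozero. We will
use the $F'$-property in the following form.

\begin{lemma}\label{decide}
Let $E\subseteq G$ be a cozero set, let $Y$ be a metrizable space, and let
$g:E\longrightarrow Y$ be continuous.
\begin{enumerate}
\item If $J\subseteq Y$ is open, then $g^{-1}(J)$ is a cozero subset of $G$.
\item If $J_0,J_1\subseteq Y$ are open and disjoint, then some neighborhood is
disjoint from $g^{-1}(J_0)$ or from $g^{-1}(J_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be the cozero set of $\varphi:G\longrightarrow[0,1]$, and let $J$ be
the cozero set of $\psi:Y\longrightarrow[0,1]$. The function equal to
$\varphi\cdot(\psi\circ g)$ on $E$ and to $0$ elsewhere is continuous, and its
cozero set is $g^{-1}(J)$. This proves (1). In (2) the two preimages are
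therefore disjoint cozero sets, and $e$ cannot belong to both closures.
\end{proof}

Give $\omega\cup\{\infty\}$ the topology of a convergent sequence.

\begin{definition}
A valuation is a continuous function
$v:D\longrightarrow\omega\cup\{\infty\}$, defined on a symmetric cozero
neighborhood $D$, such that
\begin{enumerate}
\item $v(e)=\infty$,
\item $v(x^{-1})=v(x)$ for $x\in D$,
\item $v(xy)\geq\min\{v(x),v(y)\}$ whenever $x,y,xy\in D$.
\end{enumerate}
It is nontrivial if $v^{-1}(\infty)$ is not a neighborhood.
\end{definition}

The basic example is the function $\min$ on $[\omega]^{<\omega}$. Its use to
produce $p$-points goes back to the work of Blass and Hindman \cite{BH} on
union ultrafilters.

The restriction of a valuation to a smaller symmetric cozero neighborhood is
again a valuation. We also have the usual consequence of (2) and (3):
\begin{equation}\label{strict}
\text{if } x,y,xy\in D \text{ and } v(x)<v(y), \text{ then } v(xy)=v(x).
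\tag{$*$}
\end{equation}
Indeed $v(xy)\geq v(x)$, while $x=(xy)y^{-1}$ gives
$v(x)\geq\min\{v(xy),v(y)\}$.

Condition (3) is imposed only near the identity. This is what allows us to
find many valuations without knowing that $G$ has any proper open subgroup.

\begin{lemma}\label{exist}
For every sequence $\{W_n:n\in\omega\}$ of neighborhoods there is a valuation
$v$ such that $v(x)>n$ implies $x\in W_n$.
\end{lemma}
\begin{proof}
Choose symmetric open neighborhoods $V_n\subseteq W_n$ with
$V_{n+1}^2\subseteq V_n$. By the Birkhoff--Kakutani lemma
\cite[Lemma 3.3.10]{AT} there is a continuous function
$N:G\longrightarrow[0,\infty)$ such that
$$N(e)=0,\qquad N(x^{-1})=N(x),\qquad N(xy)\leq N(x)+N(y),$$
and such that $N(x)<2^{-n}$ implies $x\in V_n$. The open sets
$$J_i=\bigcup_{n\in\omega}\left(4^{-2n-1-i},\,4^{-2n-i}\right),\qquad i=0,1,$$
are disjoint. By lemma \ref{decide} there are $i<2$ and a symmetric cozero
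neighborhood $D$ with $N[D]\cap J_i=\emptyset$. Put $r_n=4^{-2n-1-i}$, and for
$x\in D$ let
$$v(x)=|\{n:N(x)\leq r_n\}|\in\omega\cup\{\infty\}.$$
For $x\in D$ and $n\in\omega$ we have
$$v(x)>n\iff N(x)\leq r_n\iff N(x)<4r_n.$$
So each set $\{x\in D:v(x)>n\}$ is clopen in $D$, and $v$ is continuous.
Conditions (1) and (2) are clear. If $x,y,xy\in D$ and $v(x),v(y)>n$, then
$N(xy)\leq2r_n<4r_n$, hence $v(xy)>n$. This proves (3). Finally $r_n<2^{-n}$,
so $v(x)>n$ implies $x\in W_n$.
\end{proof}

For a valuation $v$ let
$$U_v=\left\{A\subseteq\omega: v^{-1}(A\cup\{\infty\})
\text{ is a neighborhood}\right\}.$$

\begin{lemma}\label{ultra}
If $v$ is a nontrivial valuation, then $U_v$ is a nonprincipal ultrafilter.
Moreover, $v[W]\cap\omega\in U_v$ for every neighborhood $W\subseteq\dom(v)$.
\end{lemma}
\begin{proof}
The family $U_v$ is closed under supersets and finite intersections. It
contains the cofinite sets because $v$ is continuous at $e$, and it does not
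contain $\emptyset$ because $v$ is nontrivial. Lemma \ref{decide}, applied to
the open sets $A$ and $\omega\setminus A$, shows that one of them belongs to
$U_v$. The last assertion is immediate from the definition.
\end{proof}

\section{Finding a $p$-point}\label{ppoint}

When $U_v$ is not a $p$-point we will obtain a second valuation $w$ and a
locally constant function $h$. Every neighborhood will contain a sequence along
which $h$ tends to infinity, and the values of $h$ on the whole sequence will
be unchanged by multiplication by any element whose $w$-value exceeds one
fixed bound. Two such functions can be made large independently of each other,
and comparing them will contradict the $F'$-property.

\begin{lemma}\label{key}
Let $v$ be a nontrivial valuation such that $U_v$ is not a $p$-point. Then
there are a nontrivial valuation $w$, a symmetric neighborhood
$O\subseteq\dom(w)$, a cozero set $E\subseteq\dom(v)$ and a continuous function
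$h:E\longrightarrow\omega$ with the following property.

For every neighborhood $W$ there are $b\in\omega$ and points
$x_k\in W\cap E$, $k\in\omega$, such that
\begin{enumerate}
\item $v(x_k)\to\infty$ and $h(x_k)\to\infty$,
\item if $y\in O$ and $w(y)>b$, then $x_ky\in E$ and $h(x_ky)=h(x_k)$ for
all $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix sets $A_0\supseteq A_1\supseteq\cdots$ in $U_v$ such that
$A_n\cap n=\emptyset$ and such that for every $A\in U_v$ some $A\setminus A_n$
is infinite. The sets $v^{-1}(A_n\cup\{\infty\})$ are neighborhoods. By lemma
\ref{exist} there is a valuation $w$, whose domain we may take to be contained
in $\dom(v)$, such that
\begin{equation}\label{vw}
w(x)>n\ \Longrightarrow\ v(x)\in A_n\cup\{\infty\}.
\tag{$**$}
\end{equation}
Since $\bigcap_nA_n=\emptyset$, we have $w^{-1}(\infty)\subseteq
v^{-1}(\infty)$. So $w$ is nontrivial.

Choose a symmetric cozero neighborhood $D$ with $D^2\subseteq\dom(w)$, and a
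symmetric neighborhood $O$ with $O^2\subseteq D$. Let
$$E=\{x\in D:v(x)<\infty\}.$$
This is a cozero set by lemma \ref{decide}.

\smallskip
{\sc Balls}. For $x\in D$ and $n\in\omega$ put
$$B_n(x)=\{z\in D:w(x^{-1}z)>n\}.$$
The relation $w(x^{-1}z)>n$ is reflexive and symmetric on $D$. It is also
transitive: for $x,z,t\in D$ the elements $x^{-1}z$, $z^{-1}t$ and their
product $x^{-1}t$ all lie in $\dom(w)$. So for each $n$ the balls $B_n(x)$
partition $D$ into open sets, and these partitions become finer as $n$ grows.

We claim that for $x\in D$,
\begin{equation}\label{bounded}
v(x)\in\omega\setminus A_n\ \Longrightarrow\
\forall z\in B_n(x)\ \ v(z)\leq v(x).
\tag{$\dagger$}
\end{equation}
Suppose that $v(x)\in\omega\setminus A_n$, $z\in B_n(x)$ and $v(z)>v(x)$. By
\eqref{strict},
$$v(x^{-1}z)=v(x^{-1})=v(x)\notin A_n\cup\{\infty\}.$$
As $w(x^{-1}z)>n$, this contradicts \eqref{vw}.

\smallskip
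{\sc The function $h$}. Call a ball \emph{bounded} if its image under $v$ is a
finite subset of $\omega$. If $x\in E$ and $n>v(x)$, then $v(x)\notin A_n$, so
$B_n(x)$ is bounded by \eqref{bounded}. Thus for $x\in E$ we can define
$$n(x)=\min\{n:B_n(x)\text{ is bounded}\},\qquad
h(x)=\max v\left[B_{n(x)}(x)\right].$$
Clearly $h(x)\geq v(x)$. Let $z\in B_{n(x)}(x)$. Then $z\in E$, and
$B_m(z)=B_m(x)$ for all $m\leq n(x)$. It follows that $n(z)=n(x)$ and
$h(z)=h(x)$. So $h$ is constant on the open set $B_{n(x)}(x)\subseteq E$. In
particular $h$ is continuous.

\smallskip
{\sc The sequence}. Let $W$ be a neighborhood. By lemma \ref{ultra} the set
$A=v[W\cap O]\cap\omega$ belongs to $U_v$. Fix $b$ such that $A\setminus A_b$
is infinite, and choose $x_k\in W\cap O$ so that the numbers $v(x_k)$ are
distinct elements of $A\setminus A_b$. Then $x_k\in E$, and (1) holds because
$h\geq v$ on $E$.

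By \eqref{bounded}, $n(x_k)\leq b$ for all $k$. If $y\in O$ and $w(y)>b$, then
$x_ky\in O^2\subseteq D$, and hence
$$x_ky\in B_b(x_k)\subseteq B_{n(x_k)}(x_k).$$
This gives (2).
\end{proof}

We also need the version with multiplication on the other side.

\begin{lemma}\label{mirror}
Lemma \ref{key} remains true when $x_ky$ is replaced by $yx_k$ in (2).
\end{lemma}
\begin{proof}
Let $w,O,E,h$ be given by lemma \ref{key}. Keep $w$ and $O$, and use the set
$E^{-1}$ and the function $z\mapsto h(z^{-1})$. Given $W$, take $b$ and points
$t_k\in W^{-1}\cap E$ as in lemma \ref{key}, and let $x_k=t_k^{-1}$. Then (1)
holds since $v(x_k)=v(t_k)$. If $y\in O$ and $w(y)>b$, then the same is true of
$y^{-1}$, and $(yx_k)^{-1}=t_ky^{-1}$. So (2) holds as well.
\end{proof}

{\sc Proof of Theorem \ref{one}}.

Assume that $G$ is not a $P$-space. By homogeneity there is a sequence of
neighborhoods whose intersection is not a neighborhood. Lemma \ref{exist} turns
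it into a nontrivial valuation $v_0$.

If $U_{v_0}$ is a $p$-point we are done. Otherwise apply lemma \ref{key} to
$v_0$, and call the resulting objects $v_1,O_1,E_1,h_1$. We will prove that
$U_{v_1}$ is a $p$-point.

Suppose that it is not. Apply lemma \ref{mirror} to $v_1$, and call the
resulting objects $v_2,O_2,E_2,h_2$. Let
$$X=\{z\in E_1\cap E_2:h_1(z)<h_2(z)\},\qquad
Y=\{z\in E_1\cap E_2:h_1(z)>h_2(z)\}.$$
The map $(h_1,h_2)$ from the cozero set $E_1\cap E_2$ to the discrete space
$\omega\times\omega$ is continuous. By lemma \ref{decide} some neighborhood
misses $X$ or misses $Y$. So we can choose a neighborhood
$W\subseteq O_1\cap O_2$ such that $W^2$ misses $X$ or misses $Y$.

First use the property of $h_2$, with the neighborhood $W$. We get
$b_2\in\omega$ and points $y_l\in W\cap E_2$ such that
\begin{enumerate}
\item[(a)] $v_1(y_l)\to\infty$ and $h_2(y_l)\to\infty$,
\item[(b)] if $x\in O_2$ and $v_2(x)>b_2$, then $xy_l\in E_2$ and
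$h_2(xy_l)=h_2(y_l)$ for all $l$.
\end{enumerate}
Next use the property of $h_1$, with the neighborhood
$\{x\in W:v_2(x)>b_2\}$. We get $b_1\in\omega$ and points $x_k\in W\cap E_1$
such that
\begin{enumerate}
\item[(c)] $v_2(x_k)>b_2$ for all $k$, and $h_1(x_k)\to\infty$,
\item[(d)] if $y\in O_1$ and $v_1(y)>b_1$, then $x_ky\in E_1$ and
$h_1(x_ky)=h_1(x_k)$ for all $k$.
\end{enumerate}
By (a), after discarding finitely many terms we may assume that $v_1(y_l)>b_1$
for all $l$. Now (b) applies to every $x_k$, and (d) applies to every $y_l$.
Thus for all $k$ and $l$,
$$x_ky_l\in W^2\cap E_1\cap E_2,\qquad h_1(x_ky_l)=h_1(x_k),\qquad
h_2(x_ky_l)=h_2(y_l).$$
If $k$ is fixed and $l$ is large, then $x_ky_l\in X$ by (a). If $l$ is fixed
and $k$ is large, then $x_ky_l\in Y$ by (c). So $W^2$ meets both $X$ and $Y$,
contrary to the choice of $W$. \qed

\section{Measurable cardinals}\label{meas}

It remains to treat the groups that are $P$-spaces.

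\medskip
{\sc Proof of Theorem \ref{two}}.

(1) Let $\mathcal C$ be a maximal family of pairwise disjoint nonempty open
sets whose closures do not contain $e$. Since $G$ is Hausdorff and has no
isolated points, $\bigcup\mathcal C$ is dense. Put
$$\mathcal I=\left\{\mathcal A\subseteq\mathcal C:
e\notin\overline{\textstyle\bigcup\mathcal A}\right\}.$$
This family contains the singletons and is closed under subsets. It is closed
under countable unions because $G$ is a $P$-space. By density,
$\mathcal C\notin\mathcal I$. By extremal disconnectedness, for every
$\mathcal A\subseteq\mathcal C$ one of $\mathcal A$ and
$\mathcal C\setminus\mathcal A$ is in $\mathcal I$. So the filter dual to
$\mathcal I$ is a countably complete nonprincipal ultrafilter on $\mathcal C$.
Its completeness is a measurable cardinal $\kappa\leq|\mathcal C|\leq|G|$.

(2) Let $U$ be a normal measure on $\kappa$. Consider $[\kappa]^{<\omega}$ with
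symmetric difference, and take the subgroups $[A]^{<\omega}$, $A\in U$, as
basic neighborhoods. This is a nondiscrete Hausdorff topological group.

Let $X_0,X_1$ be disjoint open sets. Rowbottom's theorem
\cite[Theorem 10.22]{Jech} says that for every finite coloring of
$[\kappa]^{<\omega}$ there is $A\in U$ such that each $[A]^n$ is monochromatic.
So there is $A\in U$ such that for all $n$ and $i$ the set $[A]^n$ is either
contained in $X_i$ or disjoint from it. Suppose that $s\in[A]^m\cap X_i$. Since
$X_i$ is open, there is $B\in U$ with $B\subseteq A\setminus s$ such that
$s\cup t\in X_i$ for all $t\in[B]^{<\omega}$. Hence $[A]^n\subseteq X_i$ for all
$n\geq m$. It follows that $[A]^{<\omega}$ meets at most one of $X_0,X_1$. Thus
the identity is not in the closure of two disjoint open sets, and by
homogeneity no point is. \qed

\begin{thebibliography}{99}

\bibitem{Arh}
Alexander Arhangel'skii.
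\newblock Groupes topologiques extr\'emalement discontinus.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A}, 265:822--825, 1967.

\bibitem{AT}
Alexander Arhangel'skii and Mikhail Tkachenko.
\newblock {\em Topological Groups and Related Structures}.
\newblock Atlantis Press, 2008.

\bibitem{BS}
Tomek Bartoszy\'nski and Saharon Shelah.
\newblock There may be no {H}ausdorff ultrafilters.
\newblock arXiv:math/0311064, 2003.

\bibitem{BH}
Andreas Blass and Neil Hindman.
\newblock On strongly summable ultrafilters and union ultrafilters.
\newblock {\em Transactions of the American Mathematical Society}, 304, 1987.

\bibitem{Can}
Jonathan Cancino-Manr\'{\i}quez.
\newblock Every maximal ideal may be {K}at\v{e}tov above of all $F_\sigma$
ideals.
\newblock {\em Transactions of the American Mathematical Society}, 375, 2022.

\bibitem{CG}
David Chodounsk\'y and Osvaldo Guzm\'an.
\newblock There are no {P}-points in {S}ilver extensions.
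\newblock {\em Israel Journal of Mathematics}, 232:759--773, 2019.

\bibitem{CGV}
David Chodounsk\'y, Osvaldo Guzm\'an and Jonathan Verner.
\newblock An easy proof that there may be no {P}-points.
\newblock arXiv:2608.26454, 2026.

\bibitem{GJ}
Leonard Gillman and Meyer Jerison.
\newblock {\em Rings of Continuous Functions}.
\newblock Van Nostrand, 1960.

\bibitem{Jech}
Thomas Jech.
\newblock {\em Set Theory}.
\newblock Third edition, Springer, 2003.

\bibitem{Lou}
Alain Louveau.
\newblock Sur un article de {S}. {S}irota.
\newblock {\em Bulletin des Sciences Math\'ematiques}, 96:3--7, 1972.

\bibitem{Mal}
V.~I. Malykhin.
\newblock Extremally disconnected and similar groups.
\newblock {\em Soviet Mathematics Doklady}, 16:21--25, 1975.

\bibitem{Pro}
Igor Protasov.
\newblock Filters and topologies on semigroups.
\newblock {\em Matematychni Studii}, 3:15--28, 1994.

\bibitem{RS}
Evgenii Reznichenko and Ol'ga Sipacheva.
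\newblock Discrete subsets in topological groups and countable extremally
disconnected groups.
\newblock {\em Proceedings of the American Mathematical Society},
149:2655--2668, 2021.

\bibitem{Sip1}
Ol'ga Sipacheva.
\newblock Extremally disconnected groups of measurable cardinality.
\newblock Preprint.

\bibitem{Sip2}
Ol'ga Sipacheva.
\newblock Topological groups with strong disconnectedness properties.
\newblock Preprint.

\bibitem{Sir}
S.~M. Sirota.
\newblock The product of topological groups and extremal disconnectedness.
\newblock {\em Mathematics of the USSR--Sbornik}, 8:169--180, 1969.

\bibitem{Wim}
Edward Wimmers.
\newblock The {S}helah {P}-point independence theorem.
\newblock {\em Israel Journal of Mathematics}, 43:28--48, 1982.

\bibitem{Zel}
Yevhen Zelenyuk.
\newblock On extremally disconnected topological groups.
\newblock {\em Topology and its Applications}, 153:2382--2385, 2006.

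\end{thebibliography}

\end{document}
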